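\documentclass{amsart}
\usepackage{amsmath,amssymb}

\title{Lagrangian matching invariants and monopoles on simplified broken fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LM}{\mathcal{L}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Tv}{T^{\mathrm{v}}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\CZ}{CZ}
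\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}

\begin{abstract}
Perutz conjectured that the Lagrangian matching invariants of a broken fibration are the Seiberg--Witten invariants of its total space. We prove this modulo 2 for simplified broken fibrations, and $\spinc$-structures of degree at least four on the fibre, on four-manifolds of simple type with $b^+>1$ and $b^+-b_1$ odd. When $b_1=0$, simple type is not needed if $b^+\not\equiv 1\bmod 8$, or if the degree is at least $b^+-1$. Consequently, every mod 2 Seiberg--Witten invariant of a four-manifold with $b_1=0$ and $b^+>1$ is a Lagrangian matching invariant.
\end{abstract}
\maketitle

\section{Introduction}

A broken fibration on a four-manifold $X$ is a map $\pi$ to a surface whose only singularities are Lefschetz points and circles of indefinite folds \cite{ADK}. In \cite{P1,P2}, Perutz associated with such a map, and a suitable $\spinc$-structure $\s$, a \emph{Lagrangian matching invariant} $\LM_{(X,\pi)}(\s)$. It counts pseudo-holomorphic sections of the family of symmetric products of the fibres, subject to Lagrangian conditions along the folds. He conjectured that it equals the Seiberg--Witten invariant $\SW_X(\s)$, and in particular does not depend on $\pi$. We prove the mod 2 reduction of this conjecture for broken fibrations in their standard normal form, under the hypotheses described below.

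\subsection{Statement of results}
Let $X$ be closed, connected and oriented. Following Baykur \cite{Bay}, a broken fibration $\pi\colon X\to S^2$ is {\bf simplified} if its fibres are connected, it has at most one fold circle, and its Lefschetz points all lie on the side where the fibre $\Sigma$ has higher genus. We include in the definition that this genus $g$ is at least 2 and that the vanishing cycles are non-separating. Let $F$ be the fibre class, and write
\[ \langle c_1(\s),F\rangle=2k. \]
The invariant $\LM_{(X,\pi)}(\s)$ is defined throughout the monotone range $k\geq 1$.

\begin{TheoremA}
Let $\pi\colon X\to S^2$ be a simplified broken fibration, where $b_1(X)=0$ and $b^+(X)>1$. Suppose that $k\geq 2$. If $b^+\equiv 1\bmod 8$, suppose also that $k$ is at least the largest power of $2$ dividing $(b^+-1)/2$. Then
\[ \LM_{(X,\pi)}(\s)\equiv \SW_X(\s) \pmod 2. \]
\end{TheoremA}

In this range, therefore, the mod 2 invariant depends neither on the fibration nor on its fibre class. The range is wide enough to capture all the mod 2 Seiberg--Witten invariants.

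\begin{Cor}\label{all}
Let $b_1(X)=0$ and $b^+(X)>1$, and let $\s$ be any $\spinc$-structure. Then the blow-up $\widehat X=X\#\overline{\mathbb{CP}}{}^2$ has a simplified broken fibration $\pi$ such that $\SW_X(\s)\equiv\LM_{(\widehat X,\pi)}(\widehat\s)\pmod 2$, where $\widehat\s$ is the extension of $\s$ with degree one on the exceptional sphere.
\end{Cor}

Theorem A follows from a formula which allows $b_1>0$. Let
\[ \A=(\Z/2)[U]\otimes\Lambda^*H_1(\Sigma;\Z/2),\qquad \deg U=2. \]
We regard the mod 2 reductions of the two invariants as linear functions $\LM(\s;\cdot)$ and $\SW(\s;\cdot)$ on $\A$. Both are supported in degree $d(\s)=\frac14(c_1(\s)^2-2\chi-3\sigma)$. Note that $d(\s+iF)=d(\s)+2ki$.

\begin{TheoremB}
Let $\pi\colon X\to S^2$ be a simplified broken fibration, where $b^+>1$ and $b^+-b_1$ is odd. Suppose that $k\geq 2$. Then there are elements $z_i\in\A$ of degree $2ki$ such that, for every $a\in \A$ of degree $d(\s)$,
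\[ \LM(\s;a)=\SW(\s;a)+\sum_{i\geq1}\SW(\s+iF;\,z_ia). \]
The sum vanishes if $2k\geq g$, or if $X$ has simple type, meaning that $\SW_X(\s')=0$ whenever $d(\s')>0$.
\end{TheoremB}

This is not the whole of Perutz's conjecture. We make no claim about signs, about $k\leq 1$, or about fibrations with several fold circles.

\subsection{Earlier work}
For Lefschetz fibrations, $\LM$ is the invariant of Donaldson and Smith \cite{DS}. For fibrations of high degree, Usher \cite{U1} identified it with the Gromov invariant, and so, by Taubes \cite{T1}, with $\SW$. In the presence of folds, Perutz \cite{P2} proved an index formula, a vanishing theorem and a Meng--Taubes formula, and computed examples. Lekili \cite{Le1} and Williams \cite{Wil} developed moves on broken fibrations with a view to proving invariance, and Lekili \cite{Le2} related a three-dimensional counterpart of the theory to Heegaard Floer homology. Gerig \cite{Ger} expressed mod 2 Seiberg--Witten invariants as counts of curves in near-symplectic manifolds. As Perutz points out \cite{P1}, there is no tautological correspondence between such curves and his sections, and we shall not construct one.

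Our gauge-theoretic inputs are the Lee--Taubes isomorphism between periodic and monopole Floer homology \cite{LT}, Chen's extension of it to Lefschetz cobordisms \cite{Che}, and the surgery triangle \cite{KMOS}. A relation between monopoles and the Floer homology of symmetric products was proposed by Salamon \cite{Sal}. Usher \cite{U2} observed that a doubled hyperbolic fixed point disappears when the induced map on $\sym^2(\Sigma)$ is smoothed. The smoothing in Section \ref{taut} develops that observation.

\subsection{Plan of the paper}
Cut $X$ into a trivial bundle over a disc, a Lefschetz fibration over an annulus, and a cap containing the fold. Section \ref{theories} recalls the field theories which assign invariants to these pieces.

In Section \ref{taut} we show that the symplectic and monopole theories agree on the middle piece. Holomorphic curves in the four-manifold define sections of the symmetric product, but the equation they satisfy is neither smooth nor Hamiltonian. The main point is an energy estimate which survives smoothing.

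Section \ref{caps} treats the fold, without any gauge theory near it. The parity of $b^+-b_1$ forces its attaching surface to be a Klein bottle. A resulting symmetry shows that the Lagrangian matching invariant of the cap is killed by a certain Lefschetz cobordism. The surgery triangle and a dimension count then show that the two invariants of the cap generate the same $\A$-module. The theorems are deduced in Section \ref{closed}.

\section{Three field theories}\label{theories}

Floer groups and cohomology rings have $\Z/2$ coefficients unless we say otherwise. Fix $k\geq2$ and put $n=g-1+k$. All $\spinc$-structures have degree $2k$ on $\Sigma$, and we write $w=c_1(\s)/2k$, a real cohomology class. A {\bf Lefschetz cobordism} is a Lefschetz fibration over an annulus with fibre $\Sigma$ and non-separating vanishing cycles.

In each theory, reversing the orientation of a three-manifold dualises the complex. We choose conventions so that all cobordism maps are covariant.

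\subsection{Lagrangian matching invariants}\label{LMI}
We write $Y^{[n]}$ or $W^{[n]}$ for a relative symmetric product or Hilbert scheme. As in \cite{P2}, a class $w$ induces a class $w^{[1]}$ on it. The algebra $\A$ surjects onto $H^*(\sym^n\Sigma)$ \cite{Mac}, with $U$ mapping to the class $\eta$ dual to $x+\sym^{n-1}\Sigma$.

We use closed, fibrewise-K\"ahler forms in the classes of \cite[\S4.5]{P2}, which can be written
\begin{equation}\label{class}
(1+\lambda k)\,w^{[1]}-\lambda\, c_1(\Tv),\qquad \lambda>0.
\end{equation}
The closed invariants are unchanged by deformation, so $\lambda$ may be as small as we please. The {\bf area} of a section is the integral of such a form.

Suppose that a section is altered over a small disc, or by a loop of sections over an end, so that its underlying homology class changes by $A$. By \cite[\S\S4.4--4.5]{P2}, its index changes by $\langle c_1(\s),A\rangle$ and its area by $\langle w,A\rangle$. Hence the area is determined by the limits, the index and the $\spinc$-structure. A bubble tree in a fibre, regular or nodal, has $A=mF$ with $m>0$, so it accounts for index at least $2k\geq4$. The same bound holds for discs on the matching condition \cite[\S4.1]{P2}.

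A fibred three-manifold has a Floer homology group $HF(Y,\ft)$, a finite-dimensional $\A$-module. A Lefschetz cobordism induces an $\A$-linear map for each $\spinc$-structure, and a broken fibration $Z$ over a disc has invariants $x^{\LM}(Z,\s)\in HF(\partial Z,\s|\partial Z)$. Composing these gives the sum of the invariants of the union, taken over the $\spinc$-structures with the given restrictions.

\subsection{Monopoles}\label{mon}
Let $Y$ be a closed three-manifold containing $\Sigma$, and $\omega$ a closed two-form with $\int_\Sigma\omega=1$. We perturb the Seiberg--Witten equations by a large multiple of $\omega$, with Taubes' sign. There are then no reducible solutions on $Y$. We use the following facts from \cite[Chapter VIII]{KM}.

If $[\omega]=c_1(\ft)/2k$, the perturbation is monotone and gives an $\A$-module $HM(Y,\ft)$. There are cobordism maps and relative invariants $x^{\SW}(Z,\s)$, which obey the same gluing law as above. On a closed manifold they compute $\SW$, in Taubes' chamber if $b^+=1$.

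For general $\omega$ we work over the Novikov field $\Lambda$ of $\Z/2$, weighting a trajectory by $T^{\mathrm{area}}$. Here `area' means the integral of $\omega$ against the curvature, normalised as in \cite{LT} to agree with the area of a holomorphic curve. Let $HM(Y;\Lambda)$ be the sum of the resulting groups over all $\spinc$-structures of degree $2k$.

On a monotone summand, the area of a trajectory is its index divided by $2k$, plus terms depending only on its limits. After rescaling the generators, such a summand is therefore $HM(Y,\ft)\otimes\Lambda$. A homogeneous element of $\A$, or a $\spinc$ cobordism between such summands, acts by the $\Z/2$-linear map times a single power of $T$.

\begin{Prop}\label{triangle}
Let $\gamma\subset Y_0$ be a framed knot disjoint from $\Sigma$, and suppose that $\omega$ vanishes near $\gamma$. Let $Y_1$ and $Y_2$ be the results of $(-1)$-surgery and $0$-surgery. Extend $\omega$ over the surgery cobordisms by pulling it back from the knot complement. Then the cobordism maps, summed over $\spinc$-structures, form an exact triangle
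\[ HM(Y_2;\Lambda)\xrightarrow{f_2}HM(Y_0;\Lambda)\xrightarrow{f_0}HM(Y_1;\Lambda)\xrightarrow{f_1}HM(Y_2;\Lambda). \]
\end{Prop}
\begin{proof}
This is \cite[Theorem 2.4]{KMOS} with a non-exact perturbation. The proof there uses families of metrics on composites of the cobordisms. These degenerate along the $Y_i$, and along copies of $S^3$ and $S^1\times S^2$ in the surgery region. Since $\omega$ vanishes on the latter hypersurfaces and on the pieces they bound, the moduli spaces on those pieces are unchanged and have weight one. So the same chain-level identities hold, provided that the sums converge.

For fixed limits, the topological energy of a moduli space has the form
\[ r\cdot\mathrm{area}-r'\cdot\mathrm{index}+\mathrm{const},\qquad r,r'>0. \]
Hence only finitely many non-empty moduli spaces of a given dimension have area below a given bound, and the sums converge in $\Lambda$.

The last step of the proof inverts the series $\sum_{m\geq0}U^{m(m+1)/2}$. Trajectories have non-negative energy, so the formula shows that the $T$-adic valuation of $U^m$ tends to infinity. The series therefore converges to an invertible operator.
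\end{proof}

\subsection{Periodic Floer homology}
Now let $Y\to S^1$ be fibred, and let $\omega$ be closed and fibrewise positive, with horizontal vector field $R$. A vertical complex structure $j$ defines an almost complex structure $J$ on $\R\times Y$ with $J\partial_s=R$. An {\bf orbit set} is a finite collection of closed orbits of $R$, with multiplicities, of total degree $n$. It is a {\bf generator} if its hyperbolic orbits have multiplicity one.

The differential of periodic Floer homology $HP(Y,\ft)$ counts $J$-holomorphic currents of ECH index $I=1$ between generators \cite{H1,EH}. The operator $U$ counts currents with $I=2$ through a point, and a loop in a fibre acts by counting currents with $I=1$ which meet it. Since $n>g$, we may use generic $J$ of the form just described.

\begin{Defn}
The form $\omega$ is {\bf hyperbolic} if every closed orbit of period at most $n$ is hyperbolic.
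\end{Defn}

The following device is due to Colin, Ghiggini and Honda \cite{CGH}.

\begin{Lem}
Every fibrewise positive closed two-form is cohomologous to a hyperbolic one.
\end{Lem}
\begin{proof}
We remove the elliptic orbits in increasing order of period $q$. After a small perturbation, the return map of such an orbit is a rotation on a small disc. By a Hamiltonian isotopy supported in the disc, make the angle of rotation depend on the radius, staying in $(0,2\pi)$ and equal to $\pi$ near the centre. Then perturb so that the centre is negative hyperbolic. Any new orbit meets this invariant disc, so has period at least $2q$.
\end{proof}

An almost complex structure on a Lefschetz cobordism is {\bf adapted} if it makes the projection holomorphic, is standard near the nodes, and has the above form on the cylindrical ends.

\begin{Thm}[Lee--Taubes \cite{LT}, Chen \cite{Che}]\label{LTC}
\leavevmode
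\begin{enumerate}
\item For non-degenerate $\omega$ and generic $j$, periodic and monopole Floer homology are isomorphic, with corresponding local coefficients. When $[\omega]=w$ this gives an isomorphism of $\A$-modules $HP(Y,\ft)\cong HM(Y,\ft)$.
\item Let $(W,\s)$ be a Lefschetz cobordism, with a fibrewise positive closed form in the class $w$ which is hyperbolic on both ends. For generic adapted $J$, the count of currents with $I=0$ representing $\s$ is a chain map. Under the isomorphisms of (1), it induces the monopole cobordism map.
\end{enumerate}
\end{Thm}

For compatibility with $U$, see \cite{T2,CPZ}. Compatibility with $H_1$ follows from the version with local coefficients, because in both theories a loop acts as the Bockstein of a local system over $(\Z/2)[\epsilon]/(\epsilon^2)$. Part (2) is the monotone case of Chen's comparison theorem in which there are no elliptic orbits, and hence no multiple covers.

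We shall need the following properties of the ECH index.

\begin{Lem}\label{ECH}
Suppose that the ends are hyperbolic and $J$ is generic. Let $\cC$ be a holomorphic current without fibre components, joining arbitrary orbit sets.
\begin{enumerate}
\item In $\R\times Y$ one has $I(\cC)\geq0$, with equality only if $\cC$ is $\R$-invariant. Up to translation, only countably many currents have $I=1$.
\item In a Lefschetz cobordism $W$ one has $I(\cC)\geq0$.
\item Suppose that the limits are generators, and that $I(\cC)\leq2$ (in $\R\times Y$) or $I(\cC)=0$ (in $W$). Then $\cC$ is an embedded regular curve of Fredholm index $I(\cC)$.
\end{enumerate}
\end{Lem}
\begin{proof}
Parts (1) and (3) are standard consequences of the index inequality \cite{H1,H2}.

For (2), hyperbolic orbits satisfy $\CZ(\alpha^m)=m\CZ(\alpha)$. So $I=I_1+I_2$ is the sum of a linear and a quadratic function of the relative homology class, and a simple irreducible curve $C$ has $\ind C=-\chi(C)+2I_1(C)$. Such a curve is a branched cover of a cylinder, so $\chi(C)\leq0$. From $I(C)\geq\ind C\geq0$ we get $I_2(C)\geq\frac12(\ind C-\chi(C))\geq0$. Hence
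\[ I(mC)=mI(C)+(m^2-m)I_2(C)\geq0. \]
Finally, $I$ is superadditive on currents with no common component \cite[Theorem 5.1]{H2}.
\end{proof}

\section{Pseudo-holomorphic sections with tautological ends}\label{taut}

Throughout this section, $\omega$ represents $w$ and is hyperbolic on the ends. Our aim is the following result.

\begin{Thm}\label{comparison}
There are isomorphisms of $\A$-modules $HF(Y,\ft)\cong HM(Y,\ft)$, depending on $\omega$ and $j$, which intertwine the maps induced by every $\spinc$ Lefschetz cobordism.
\end{Thm}

\subsection{The tautological equation}
Let $J$ be adapted to $W$, where $W$ may be $\R\times Y$. Near a regular point, choose a holomorphic coordinate $\zeta$ on the base and a function $z$ which is a holomorphic coordinate on each fibre. A graph $z(\zeta)$ is $J$-holomorphic when $\bar\partial z=b(\zeta,z)$, for a certain smooth function $b$. Given $m$ such graphs, the power sums $p_r=\sum z_i^r$, which are fibre coordinates on the symmetric product, satisfy
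\begin{equation}\label{tauteq}
\bar\partial p_r=\sum_i r z_i^{r-1}\,b(\zeta,z_i),\qquad r=1,\dots,m.
\end{equation}
Near a node $J$ is integrable, and we use the Cauchy--Riemann equation on the Hilbert scheme. Taking products over clusters of points gives the {\bf tautological equation} for sections of $W^{[n]}$. Its right-hand side is continuous, and smooth away from the diagonal $\Delta$. We consider solutions locally of class $L^p_1$, with $p>2$.

The next lemma is the tautological correspondence of \cite{DS,U1}.

\begin{Lem}\label{currents}
The solutions are exactly the sections defined by $J$-holomorphic currents of degree $n$ without fibre components.
\end{Lem}
\begin{proof}
A current defines a continuous section which solves the equation off a discrete set. Since the right-hand side is bounded, it is a solution everywhere.

Conversely, let $u$ be a solution, and let $O$ be the open set of regular values at which $u$ has the largest number of distinct points. Over $O$ the multiplicities are locally constant, and the power sums are an immersive function of the distinct points. So each of these points solves $\bar\partial z=b$.

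Near a regular value in $\partial O$, let $D$ be the product of the differences of distinct points lying in a common cluster, extended by zero outside $O$. Then $D$ is continuous, and $|\bar\partial D|\leq C|D|$ on $O$. Hence $De^{-v}$ is holomorphic on $O$ for some continuous function $v$. By Rad\'o's theorem it is holomorphic throughout, so its zeros are isolated. Thus the complement of $O$ is discrete, and the curve over $O$ extends across it by removal of singularities. The same argument applies at a critical value, the cluster at the node being holomorphic already.
\end{proof}

A {\bf $\delta$-smoothing} is obtained by replacing the right-hand side, using a partition of unity, by a smooth one which is uniformly within $\delta$ of it. We arrange that, as $\delta\to0$, the convergence is smooth away from $\Delta$. A smoothing is the equation for holomorphic sections of a smooth almost complex structure on $W^{[n]}$ which makes the projection holomorphic. Over a compact part of the base it may be used to compute $\LM$.

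The right-hand sides are uniformly bounded. By the usual rescaling argument and $L^p$ estimates, solutions with $\delta\to0$ and locally bounded energy subconverge, modulo spheres in the fibres, to a solution of the tautological equation. The convergence is in $L^p_1$ away from the bubbling points.

\subsection{An energy estimate}\label{energysec}
On $\R\times Y$ the tautological equation reads
\begin{equation}\label{floer}
\partial_su+j(\partial_tu-R_0(u))=0,
\end{equation}
where $R_0$ is the continuous vector field on $Y^{[n]}$ induced by $R$. Its stationary solutions are the finitely many orbit sets. Those which avoid $\Delta$ are the generators, and they are non-degenerate. Choose small disjoint closed tubular neighbourhoods $B_x\subset Y^{[n]}$ of the orbit sets $x$.

We first arrange that smoothing destroys the other orbit sets. Along a hyperbolic orbit $\alpha$, the linearised flow is $\dot z=c\bar z$, with $c>0$, in a frame defined up to sign. Take $j$ close to the standard complex structure in this frame. Then there is a fibrewise holomorphic coordinate $z$ centred on $\alpha$, defined up to sign, with $\real(z\,dz(R))\geq0$ near $\alpha$.

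If $x$ contains $\alpha$ with multiplicity at least two, let $\psi_x=\sum z_i^2$, summed over the points near $\alpha$. This is a smooth, fibrewise holomorphic function on $B_x$, and $\real d\psi_x(R_0)\geq0$. Because $p_2$ is a coordinate, there is a vertical vector field $v$ on $B_x$ with $d\psi_x(v)=1$. By adding a small multiple of $v$ to $R_0$ before smoothing, we obtain for every $\delta$ a smoothing $R'$ such that
\begin{equation}\label{smoothing}
\begin{cases} R'=R_0\ \text{ on }B_x & \text{if $x$ is a generator},\\ \real d\psi_x(R')>0\ \text{ on }B_x&\text{otherwise.}\end{cases}
\end{equation}
An end carrying equation \eqref{floer}, with such an $R'$ in place of $R_0$, is called {\bf tautological}. Since $R'$ is not Hamiltonian, we need a substitute for the energy identity.

\begin{Lem}\label{potential}
There are a closed fibrewise-K\"ahler form $\Omega$ on $Y^{[n]}$ representing $w^{[1]}$, and continuous functions $f$ and $h$, with the following property. For compactly supported $\rho(s)$, put
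\[ G_\rho(u)=\int\rho\,u^*\Omega+\int\big(\rho'\,h(u)-\rho''f(u)\big)\,ds\,dt. \]
If $u$ solves \eqref{floer} and has current $\cC$, then $G_\rho(u)=\int_{\cC}\rho\,\omega$.
\end{Lem}
\begin{proof}
The class $\eta$ is ample, so $w^{[1]}$ contains a fibrewise-K\"ahler form $\Omega$. Pull it back to the $n$-fold fibre product $\widetilde Y$ of $Y$. There it equals $\widetilde\omega+d\beta$, where $\widetilde\omega$ is the sum of the pullbacks of $\omega$ and $\beta$ is symmetric.

Let $\widetilde R$ be the product vector field. For a function $f$, define $d^cf$ by $d^cf(\widetilde R)=0$ and $d^cf(\xi)=-df(j\xi)$ for vertical $\xi$. By the $\partial\bar\partial$-lemma, there is a smooth symmetric $f$ such that $\beta-d^cf$ is closed on the fibres. Its fibrewise class is pulled back from that of a fibrewise closed one-form $\beta'$ on $Y^{[n]}$. After replacing $\Omega$ by $\Omega-d\beta'$ and discarding an exact term, we have $\beta=d^cf+h\,dt$.

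The solution $u$ lifts to a smooth map $\widetilde u$ from a branched cover of its domain into $\widetilde Y$. Since $\partial_t\widetilde u=\widetilde R+j\partial_s\widetilde u$, we have $\beta(\partial_t\widetilde u)=h+\partial_sf$. Integrating by parts twice gives the formula.
\end{proof}

Let $\Theta$ be a closed form, of type $(1,1)$ on the fibres, such that $\Omega_\lambda=\Omega+\lambda\Theta$ represents \eqref{class}. Fix a smooth $\rho\geq 0$, positive exactly on $(-1,1)$, whose integer translates $\rho_m$ sum to one. Put
\[ E_m(u)=\int\rho_m|\partial_su|^2\,ds\,dt. \]
Call $m$ {\bf quiet} for $u$ if $u$ maps $[m-1,m+1]\times S^1$ into one of the $B_x$. A {\bf run} is an interval of quiet integers.

\begin{Prop}\label{energy}
There is a constant $C$ such that the following holds for all sufficiently small $\lambda$ and $\delta$. Let $u$ solve the smoothed equation on $[a-1,b+1]\times S^1$. Put $\chi=\sum_{m=a}^b\rho_m$, and let $\mathcal E$ be the set of integers in $[a,b]$ which are not quiet. Then
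\begin{equation}\label{coarse}
\sum_{m\in\mathcal E}(1+E_m)\leq C\Big(C+\int\chi\,u^*\Omega_\lambda\Big),
\end{equation}
and $E_m\leq C$ for quiet $m$. Moreover, $\int\chi|\partial_su|^2$ obeys a bound of the form \eqref{coarse}, with a constant depending on $R'$.
\end{Prop}
\begin{proof}
Write $G_m=G_{\rho_m}(u)$. Since $u^*\Omega\geq(\frac12|\partial_su|^2-C)\,ds\,dt$, we have
\begin{equation}\label{EG}
E_m\leq 2G_m+C.
\end{equation}
On $B_x$ the form $\Omega$ has a primitive $\kappa$. For quiet $m$, Stokes' theorem and the inequality $|\rho'|^2\leq C\rho$ give $G_m\leq C(1+E_m)^{1/2}$. Hence $E_m\leq C$.

We claim that there is an $\hbar>0$ such that, uniformly in $u$ as $\delta\to0$,
\begin{enumerate}
\item[(a)] $G_m\geq-o(1)$;
\item[(b)] $G_{m-1}+G_m+G_{m+1}\geq\hbar$ if $m$ is not quiet;
\item[(c)] the sum of the $G_m$ over any run is at least $-o(1)$.
\end{enumerate}

{\bf Step 1: proof of (a) and (b).}
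Let $\sigma$ be $\rho_0$ or $\rho_{-1}+\rho_0+\rho_1$. Take solutions $u_\nu$ with $\delta_\nu\to0$ and $\limsup G_\sigma(u_\nu)\leq0$. By \eqref{EG} they subconverge on $\{\sigma>0\}$ to a current $\cC$, together with bubbles at points $\zeta_i$. If $0\leq\widetilde\sigma\leq\sigma$ has compact support in $\{\sigma>0\}$, then $G_\sigma\geq G_{\widetilde\sigma}-C\|\sigma-\widetilde\sigma\|_{C^2}$. Letting $\widetilde\sigma$ tend to $\sigma$ and using Lemma \ref{potential}, we find
\[ \liminf G_\sigma(u_\nu)\geq\int_{\cC}\sigma\,\omega+\sum_i\sigma(\zeta_i)\cdot(\text{area of the bubbles at }\zeta_i). \]
All the terms on the right are non-negative, which proves (a). They must all vanish, so there are no bubbles and $\cC$ is $\R$-invariant. For the second choice of $\sigma$, it follows that $0$ is quiet for $u_\nu$ when $\nu$ is large. This proves (b).

{\bf Step 2: proof of (c).}
For a run $[a',b']$ in $B_x$, the sum equals $\mathcal A_{b'}-\mathcal A_{a'-1}$, where
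\[ \mathcal A_m=\int_{[m,m+1]\times S^1}\big(\rho_m'\,(h(u)-\kappa(\partial_tu))-\rho_m''f(u)\big)\,ds\,dt. \]
These quantities are bounded, and continuous under $L^p_1$ convergence.

Suppose there are runs with $\delta_\nu\to0$ whose sums are at most $-\epsilon$. By (a), their lengths tend to infinity. Viewed from either end of the run, the solutions subconverge to a solution of \eqref{floer} on a half-cylinder in $B_x$. For this limit the $G_m$ are non-negative and have bounded partial sums. By Step 1, its translates converge to $x$.

Hence there is an $m_0$ such that, for large $\nu$, the values of $\mathcal A$ at distance $m_0$ from the two ends of the run are within $\epsilon/4$ of its value at $x$. The middle of the run thus contributes at least $-\epsilon/2$. By (a) the remaining terms, whose number is bounded, contribute at least $-o(1)$. This is a contradiction.

{\bf Step 3: the estimate \eqref{coarse}.}
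Choose at least $(|\mathcal E|-2)/3$ elements of $\mathcal E\cap(a,b)$ at mutual distance at least three, and apply (b) to them. The integers outside the resulting triples consist of at most $|\mathcal E|$ integers which are not quiet, and at most $|\mathcal E|+1$ runs. So
\[ \sum_{m=a}^bG_m\geq\tfrac13\hbar\,(|\mathcal E|-2)-o(1)\,(2|\mathcal E|+1). \]
This bounds $|\mathcal E|$ in terms of $\sum G_m$. By (c) and \eqref{EG}, we get a bound of the same kind on $\sum_{\mathcal E}E_m$. Since $\chi$ is constant on $[a,b]$, the sum $\sum G_m=G_\chi$ differs from $\int\chi\,u^*\Omega$ by a bounded amount. This proves \eqref{coarse} for $\lambda=0$.

The form $\Theta$ is exact on each $B_x$, so each run contributes a bounded amount to $\int\chi\,u^*\Theta$. Therefore $|\int\chi\,u^*\Theta|\leq C+C\sum_{\mathcal E}(1+E_m)$, and this error can be absorbed when $\lambda$ is small.

{\bf Step 4: the total energy.}
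It remains to bound the energy of each run. If $x$ is a generator, then $R'=R_0$ on $B_x$. Lemma \ref{potential} gives $E_m\leq CG_m$, and the sum of the $G_m$ is bounded by Step 2. If $x$ is not a generator, the equation gives $(\partial_s+i\partial_t)\psi_x(u)=i\,d\psi_x(R')$, so that
\[ \frac{d}{ds}\int_{S^1}\imag\psi_x(u)\,dt=\int_{S^1}\real d\psi_x(R')\,dt. \]
By \eqref{smoothing} the right side has a positive lower bound. Since $\psi_x$ is bounded, the run has bounded length.
\end{proof}

\subsection{Floer theory}
\begin{Prop}\label{TQFT}
For small $\lambda$ and $\delta$, and generic $R'$, the field theory of Section \ref{LMI} extends to fibrations some of whose ends are tautological. The complex of a tautological end has the generators as a basis, and its homology is canonically isomorphic to $HF(Y,\ft)$.
\end{Prop}
\begin{proof}
On the total space we use a closed form in the class \eqref{class} which equals $\Omega_\lambda$ on the tautological ends. We check the points at which Floer's construction uses the Hamiltonian property.

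\emph{Energy.} The area is fixed by the index. Over the compact part of the base, area bounds energy up to a constant. Over a tautological end, or a neck of any length, it does so by Proposition \ref{energy}.

\emph{Asymptotics.} A stationary solution has zero area, so by \eqref{coarse} it lies in some $B_x$. By Step 4 above, $x$ is a generator, and the solution is $x$ itself. On $B_x$ the equation is the ordinary Floer equation for $\widetilde\omega$. Exponential decay, breaking and gluing therefore hold as usual.

\emph{Transversality.} A non-stationary trajectory must leave the neighbourhoods of the generators, since otherwise it has zero energy. We may vary $R'$ in any vertical direction there, so the argument of \cite{FHS} applies.

\emph{Bubbling.} A bubble costs index at least four, and can absorb at most one incidence condition, of codimension at most two. It therefore cannot occur in the moduli spaces of dimension at most one which define the theory.

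Thus the differential, the module structure and the relative invariants are defined, and satisfy the gluing law. Cylinders with one Hamiltonian end and one tautological end give mutually inverse isomorphisms.
\end{proof}

\subsection{Sections versus curves}
\begin{Lem}\label{index}
The Fredholm index of a section joining two generators equals the ECH index of its relative homology class.
\end{Lem}
\begin{proof}
This is the calculation of \cite[\S4.4]{P2}, which applies because the limits avoid $\Delta$. Make the section transverse to $\Delta$, with intersection number $N_\Delta$. It sweeps out an embedded surface $C$, branched over the base at the intersection points.

The vertical tangent bundle of the section is the direct image of $\Tv W|C$, modified at the branch points. The operator on $\Tv W|C$ has index $\chi(C)+2c_\tau+\CZ$, where $\CZ$ is the signed sum over the ends. A positive branch point contributes $-1$ to $\chi(C)$ and $+2$ through the modification. Negative branch points contribute oppositely, since the two kinds can be created in pairs. So the index is $2c_\tau+N_\Delta+\CZ$.

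Pushing $C$ off itself by a vertical vector field gives $Q_\tau=c_\tau+N_\Delta$. Hence the index is $c_\tau+Q_\tau+\CZ=I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
We show that, for small $\delta$, the complex of a tautological end is the periodic Floer complex, with the same module operators and the same map for a given $(W,\s)$. Applied to a product cobordism, this shows that the identification is independent of the smoothing. The theorem then follows from Theorem \ref{LTC} and Proposition \ref{TQFT}.

{\bf Step 1: every section is close to a curve.}
Take sections $u_\nu$ contributing to one of these counts, with $\delta_\nu\to0$. Their areas are bounded. By \eqref{coarse}, so are their local energies and the number of integers which are not quiet. After passing to a subsequence, they converge to a finite chain of solutions of the tautological equation, with bubbles.

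Each solution in the chain is eventually quiet, and so tends to orbit sets, as in Step 2 of the proof of Proposition \ref{energy}. Consecutive solutions are joined through a run in some $B_x$, so their limits match. The index of $u_\nu$ is the sum of the ECH indices of the corresponding currents, plus at least four for each bubble tree. By Lemmas \ref{ECH} and \ref{index} there are no bubbles.

For the differential, the action of a loop, and the cobordism map, the same lemmas show that the chain has only one member. For $U$, choose the base point off all currents with $I\leq1$. The member passing through it then has $I=2$, and is again the only one.

Thus $u_\nu$ lies in the neighbourhoods of its two limits outside a fixed compact set. By exponential decay it converges in $L^p_1$, after translation in the case of the differential, to the section $u_C$ of one of the finitely many embedded curves $C$ counted by periodic Floer homology.

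{\bf Step 2: linearising at $u_C$.}
For generic $J$, these curves avoid the nodes and have only simple tangencies with the fibres, since the contrary conditions have codimension two. Near a tangency, use the coordinates $z_1+z_2$ and $y^2$, where $y=z_1-z_2$. The right-hand side of \eqref{tauteq} is a smooth even function of $y$. As a function of $y^2$ it is therefore Lipschitz, and smooth where $y\neq0$.

The section $u_C$ meets $\Delta$ in finitely many points. By dominated convergence, the tautological equation defines a map $L^p_1\to L^p$ which is differentiable at $u_C$. Its derivative $\mathcal D$ is a Cauchy--Riemann operator with bounded zeroth-order term, of index $I(C)$.

Away from the tangencies, an element of $\ker\mathcal D$ is a vertical vector field along $C$ solving the linearised equation. At a tangency it is $O(1/|y|)$, whereas the projection from the vertical bundle to the normal bundle of $C$ is $O(|y|)$. Its normal component is therefore bounded, and extends to an element of the kernel of the normal operator of $C$. This defines an injection of $\ker\mathcal D$ into a space of dimension $I(C)$. So $\mathcal D$ is surjective and the injection is an isomorphism.

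Now impose the incidence condition or, for the differential, a slice for the translation action. We may suppose that it is imposed away from the tangencies. The resulting operator $\widehat{\mathcal D}$ is invertible.

{\bf Step 3: counting.}
On the ball of radius $r$ about $u_C$ in $L^p_1$, the smoothed equation, with its constraint, differs from $\widehat{\mathcal D}$ by $o(r)+O(\delta)$. Fix $r$ small and then take $\delta$ small. The linear homotopy between the two maps has no zeros on the boundary of the ball. It is a smooth homotopy of Fredholm maps of index zero, and its zero set is compact, by elliptic estimates and non-degeneracy of the limits. So the ball contains an odd number of solutions. By Step 1, there are no solutions outside these balls.
\end{proof}

From now on we identify $HF(Y,\ft)$ with $HM(Y,\ft)$, using the dual identification for $-Y$.

\section{Caps}\label{caps}

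Let $\gamma\subset\Sigma$ be a non-separating circle, and $\bar\Sigma$ the result of surgery along it. Put
\[ M=\sym^n\Sigma,\qquad\bar M=\sym^{n-1}\bar\Sigma,\qquad N=\dim H^*(\bar M). \]

\subsection{Trivial bundles}
\begin{Lem}\label{trivial}
\leavevmode
\begin{enumerate}
\item Each of $x^{\LM}(\Sigma\times D^2)$ and $x^{\SW}(\Sigma\times D^2)$ generates $HM(\Sigma\times S^1,\ft)$ as an $\A$-module, where $\ft$ is the product $\spinc$-structure.
\item Let $K_0=(\bar\Sigma\times D^2)\,\natural\,(S^1\times D^3)$, with $\Sigma$ embedded in the boundary by tubing $\bar\Sigma$ over the $1$-handle. Suppose that $\omega$ extends over $K_0$. Then $HM(\partial K_0;\Lambda)$ has dimension $2N$, and is generated over $\A\otimes\Lambda$ by the invariant of $K_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
We use the following observation. Let $P$ be a closed $m$-manifold with a surjection $\A\to H^*(P)$. Suppose that $x$ lies in an $\A$-module and that $\bar x$ is a functional, with $\langle\bar x,ax\rangle=0$ for $\deg a<m$ and $\langle\bar x,ax\rangle=\int_Pa$ for $\deg a=m$. Then $\dim\A x\geq\dim H^*(P)$. Indeed, on lifts of a homogeneous basis, the form $\langle\bar x,aa'x\rangle$ is block triangular, and is non-singular by Poincar\'e duality.

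For (1), take as monodromy the flow of a small Morse function with $2g+2$ critical points. All generators of the periodic Floer complex then lie in the product class, and there are $\dim H^*(M)$ of them. So $\dim HM(\Sigma\times S^1;\Lambda)\leq\dim H^*(M)$.

Pairing two discs gives the invariants of $\Sigma\times S^2$ in the classes $n[S^2]+iF$. In both theories the moduli space is empty for $i<0$, and is a regular copy of $M$ for $i=0$. It consists of constant sections in one theory and of effective divisors in the other. The observation applies with $P=M$.

For (2), we have $\partial K_0=(\bar\Sigma\times S^1)\#(S^1\times S^2)$. Proposition \ref{triangle}, applied to an unknot, bounds the dimension by $2\dim HM(\bar\Sigma\times S^1;\Lambda)\leq2N$. The double of $K_0$ is $(\bar\Sigma\times S^2)\#(S^1\times S^3)$. Its invariants are those of $\bar\Sigma\times S^2$, with the new circle inserted \cite[Proposition 2.2]{OS}. The observation applies over $\Lambda$, with $P=\bar M\times S^1$.
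\end{proof}

\subsection{Klein caps}
\begin{Defn}
A {\bf Klein cap} is a broken fibration $K$ over a disc, with no Lefschetz points and one fold circle, whose fibre is $\bar\Sigma$ over the centre and $\Sigma$ over the boundary, and whose attaching surface $Q\subset\partial K$ is a Klein bottle.
\end{Defn}

The surface $Q$ is swept out by $\gamma$. The manifold $K$ is obtained from $K_0$ by attaching a 2-handle which runs twice, algebraically, over the 1-handle, and whose belt circle is $\gamma$ with the fibre framing \cite{Bay}. So $H_2(K;\Z)=\Z F$.

It follows that $K$ has one or two $\spinc$-structures of degree $2k$, according to whether $H_1(K;\Z)$ is torsion-free or not. They have the same real Chern class. Their restrictions to $\partial K$ are distinct, because the kernel of restriction on $H^2$ is the image of $H_2(K;\Z)$, which is zero.

\begin{Prop}\label{lower}
For a Klein cap, $\dim\A\,x^{\LM}(K,\s)\geq N$.
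\end{Prop}
\begin{proof}
We recall from \cite{P1} that the matching condition is, fibrewise, the graph of a circle bundle $\pr\colon V\to\bar M$, where $V\subset M$ is a coisotropic hypersurface. The class $\eta$, and the classes of loops disjoint from $\gamma$, restrict to $V$ as pullbacks of the corresponding classes on $\bar M$. The class of a loop crossing $\gamma$ once has degree one on the circle fibre. By the Leray--Hirsch theorem, $\A$ surjects onto $H^*(V)$, which has dimension $2N$. The Euler class of $V$ vanishes.

{\bf Step 1: a flat model.}
Over the inner disc, the two-form differs from a product form on $\bar M\times D^2$ by $d\kappa$, where $\kappa$ vanishes on the fibres. Subtract $d\kappa$. On the outer side subtract $d(H\,dt)$, where $H$ extends the pullback of $\kappa(\partial_t)$ to the family of hypersurfaces $V$. The matching condition remains isotropic. We take the form on the outer annulus to be pulled back from $Y^{[n]}$, where $Y=\partial K$.

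Parallel transport preserves the matching condition. So the monodromy $\Phi$ of $Y^{[n]}$ preserves $V$ and each fibre of $\pr$. It reverses the orientation of these circles, because $Q$ is a Klein bottle \cite[\S4.3]{P2}. Its fixed set in $V$ is therefore a double cover $P\to\bar M$. It is a clean fixed set, since the two normal eigenvalues of $D\Phi$ are negative.

By \cite[\S4.3]{P2}, the $\spinc$-structures on $K$ correspond to the homotopy classes of sections of the matching condition which cover a constant section of $\bar M\times S^1$. The lifts of a given constant section form two classes, each containing one point of $P$. Spheres in $\bar M$ do not exchange them, as the Euler class vanishes. Hence the $\spinc$-structures correspond to the components $P_\s$ of $P$.

The hypersurface of $Y^{[n]}$ swept out by $V$ is invariant under parallel transport. Closed orbits inside it have odd intersection number with it, because $\Phi$ reverses its co-orientation. All other closed orbits miss it. Therefore $P_\s$ is the entire fixed set in the sector $\s|Y$.

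{\bf Step 2: the cohomology of $P_\s$.}
Let $\mathcal I$ be the image of $\A$ in $H^*(P_\s)$. We claim that $\dim\mathcal I=N$, and that $\mathcal I$ contains $H^i(P_\s)$ for all $i\neq n-1$. This is clear if $P$ is disconnected, since then $P_\s\cong\bar M$.

Suppose that $P$ is connected, with deck involution $\iota$ and classifying element $0\neq e\in H^1(\bar M)$. Cutting each oriented circle at its two fixed points exhibits $V$ as the mapping torus of $\iota$. By the Wang sequence, $\mathcal I=\ker(1+\iota^*)$, and this has dimension $\frac12\dim H^*(V)=N$.

By the Gysin sequence of the double cover, $1+\iota^*=\pr^*\pr_!$ vanishes on $H^i(P)$ whenever multiplication by $e$ is exact at $H^i(\bar M)$. In degrees at most $n-1$, the ring $H^*(\bar M)$ agrees with $(\Z/2)[U]\otimes\Lambda^*H_1(\bar\Sigma)$ \cite{Mac}. So exactness holds for $i<n-1$, and by Poincar\'e duality for $i>n-1$. This proves the claim.

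{\bf Step 3: the double.}
Glue $K$ to its mirror image, using the flat structure and an almost complex structure which preserves the horizontal spaces. Holomorphic sections have non-negative area. Those of area zero which represent $\s$ are the horizontal sections, and they form a copy of $P_\s$.

These sections are regular. By the energy identity, the kernel of the linearised operator consists of parallel sections, so has dimension $2n-2$. This is also the index, since the linear problem deforms to the sum of a trivial problem of rank $n-1$ on $S^2$ and a problem of rank one and Maslov index zero on an annulus. Hence the area-zero invariant of the double is $a\mapsto\int_{P_\s}a$.

{\bf Step 4: Floer homology.}
Perturb $\Phi$ by a small Hamiltonian which is Morse on $P_\s$. The areas of all trajectories, and of all sections over the cap and its mirror image, are then close to non-negative integers. Filter by these integers. By Po\'zniak's theorem \cite{Poz}, the part with area near zero has homology $H_*(P_\s)$, on which $\A$ acts by cap product.

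Let $x$ be the cycle defined by $K$, and $\bar x$ the cocycle defined by its mirror image. Their leading terms $x_0\in H_*(P_\s)$ and $\bar x_0\in H^*(P_\s)$ are homogeneous. By Step 3 and gluing, $\langle\bar x_0,a\cap x_0\rangle=\int_{P_\s}a$. The top class lies in $\mathcal I$, so $x_0=[P_\s]$ and $\bar x_0=1$.

In the spectral sequence of the filtration, the $r$th differential changes the degree in $H_*(P_\s)$ by the odd number $2kr-1$. The classes in $\mathcal I\cap[P_\s]$ are leading terms of cycles $ax$, so the differentials vanish on them. The classes in $\mathcal I$ are leading terms of cocycles $a\bar x$, so they annihilate the images of the differentials. By Step 2, a first non-zero differential would have to map $H_{n-1}(P_\s)$ to itself, which parity forbids.

So the spectral sequence degenerates. As $a$ runs over lifts of a homogeneous basis of $\mathcal I$, the classes $ax$ are linearly independent.
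\end{proof}

\subsection{A cancellation}
Let $W$ be the Lefschetz cobordism starting from $\partial K$ with a single critical point, whose vanishing cycle is $\gamma$. Put $Z=K\cup W$. The Lefschetz thimble and the thimble of the fold join to form a sphere $E$ of square $-1$. Indeed, $Z$ is the isotropic blow-up, in the sense of \cite{ADK}, of another Klein cap $K'$. Thus $H_2(Z;\Z)=\Z F\oplus\Z E$.

A $\spinc$-structure $\s$ on $Z$ is determined by its boundary value and the odd number $\langle c_1(\s),E\rangle$. Let $\s^*$ be obtained by changing the sign of this number. This involution has no fixed points.

\begin{Lem}\label{cancel}
$x^{\LM}(Z,\s)=x^{\LM}(Z,\s^*)$.
\end{Lem}
\begin{proof}
We carry the critical value once around the annulus. The part of $Z$ over $\{1\leq|\zeta|\leq3\}$, outside the fold, is obtained from a $\bar\Sigma$-bundle by plumbing. That is, each fibre has two discs, with coordinates $x$ and $y$ which are exchanged by the monodromy, and these are replaced by $\{xy=b(\zeta)\}$. Take
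\[ b_\theta(\zeta)=\epsilon\big(\zeta-\beta(|\zeta|)e^{i\theta}\big),\qquad\theta\in\R/2\pi\Z, \]
where $\beta$ is non-increasing, equals $2$ on $[1,5/2]$, and vanishes near $3$. The only zero of $b_\theta$ is $2e^{i\theta}$, which gives the Lefschetz point.

Over $|\zeta|=1$, attach the fold along the Klein bottle $\{|x|=|y|\}$. Its other side is the original $\bar\Sigma$-bundle, up to a contractible choice, and we fill this in by $\bar\Sigma\times D^2$ as before. We obtain a loop of broken fibrations which is constant near the boundary. By deformation invariance, $x^{\LM}(Z,\cdot)$ is invariant under the monodromy of this loop.

The spheres $E_\theta$ over the radial arcs from $2e^{i\theta}$ to the fold form a continuous family. As $\theta$ goes around, their equator $\gamma$ sweeps out the Klein bottle and returns with its orientation reversed. So the monodromy sends $E$ to $-E$, and $\s$ to $\s^*$.
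\end{proof}

\subsection{Comparison with the monopole invariant}
\begin{Thm}\label{klein}
For a Klein cap, $\A\,x^{\LM}(K,\s)=\A\,x^{\SW}(K,\s)$.
\end{Thm}
\begin{proof}
Apply Proposition \ref{triangle} to $\gamma\subset Y_0=\partial K$, with the fibre framing. We represent $w$ by a form $\omega$ which vanishes near $Q$, as we may since $H^2(Q;\R)=0$. The cobordism from $Y_0$ to $Y_1$ is $W$. We have $Y_2=\partial K_0$, and the cobordism from $Y_2$ to $Y_0$ is the closure of $K\setminus K_0$.

The form $\omega$ vanishes on $E$. It also vanishes on the belt sphere of the 1-handle of $K_0$, which is obtained from $Q$ by surgery along $\gamma$. Its class on $K\setminus K_0$ is therefore the restriction of $w$, and it extends over $K_0$. The image of $H_2(Y_1;\Z)$ in $H_2(Z;\Z)$ is $\Z F$, so every $\spinc$-structure on $Z$ restricts to a monotone summand of $HM(Y_1;\Lambda)$.

By Lemma \ref{trivial}(2) and exactness,
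\begin{equation}\label{kernel}
\ker f_0=(\A\otimes\Lambda)\,\xi^{\SW},\qquad\xi^{\SW}=\sum_{\s}T^{e(\s)}x^{\SW}(K,\s),
\end{equation}
for certain exponents $e(\s)$, and
\begin{equation}\label{count}
\dim\ker f_0+\dim\coker f_0=2N.
\end{equation}

Define $\xi^{\LM}$ in the same way as $\xi^{\SW}$, with the same exponents. By Theorem \ref{comparison} and the gluing law,
\[ f_0(\xi^{\LM})=\sum_{\s\in\spinc(Z)}T^{e(\s)}x^{\LM}(Z,\s), \]
where $T^{e(\s)}$ is now the weight of the monopole invariant of $(Z,\s)$. Adding $\langle c_1(\s),E\rangle E$ to a relative class changes $\s$ to $\s^*$, and alters neither its index nor its $\omega$-area. Hence $e(\s^*)=e(\s)$, and Lemma \ref{cancel} gives $f_0(\xi^{\LM})=0$. By Proposition \ref{lower}, the submodule $(\A\otimes\Lambda)\,\xi^{\LM}$ of $\ker f_0$ has dimension at least $N$.

Now read $W$ backwards, as a Lefschetz cobordism from $-Y_1$ to $-Y_0$. It induces the transpose of $f_0$, and $-Y_1$ bounds the mirror image of the Klein cap $K'$. The same argument gives $\dim\coker f_0\geq N$. By \eqref{count} both dimensions equal $N$, and so by \eqref{kernel}
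\[ (\A\otimes\Lambda)\,\xi^{\LM}=(\A\otimes\Lambda)\,\xi^{\SW}. \]

Project to the summand of $\s|Y_0$. We find that the subspaces $\A\,x^{\LM}(K,\s)$ and $\A\,x^{\SW}(K,\s)$ become equal after tensoring with $\Lambda$. They are therefore equal.
\end{proof}

\section{Closed four-manifolds}\label{closed}

\begin{proof}[Proof of Theorem B]
Write $X=(\Sigma\times D^2)\cup W\cup K$, where $W$ is a Lefschetz cobordism containing all the Lefschetz points. If there is no fold, $K$ is a second copy of $\Sigma\times D^2$.

Otherwise $K$ is a Klein cap. Indeed, Theorem D of \cite{P2} gives $d(\s)=\mu+2n-1$, where the Maslov index $\mu$ is even when the attaching surface is a torus. But $d(\s)\equiv1+b_1+b^+$ is even, so $\mu$ is odd.

Let $x^{\LM}$ and $x^{\SW}$ be the invariants of the first disc, and $y^{\LM}$ and $y^{\SW}$ those of $K$. By Lemma \ref{trivial}(1) and Theorem \ref{klein}, the two members of each pair generate the same $\A$-module.

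If $x'=zx$ and $x=z'x'$, we may assume that $z$ has constant term one: if it does not, replace it by $z+1+zz'$. Hence $x^{\LM}=z_xx^{\SW}$ and $y^{\LM}=z_yy^{\SW}$, where $z=z_xz_y$ has constant term one.

Both end pieces have second homology $\Z F$. So the $\spinc$-structures which agree with $\s$ on all three pieces are the $\s+iF$. Let $f$ be the map of $(W,\s)$, which is the same in the two theories by Theorem \ref{comparison}. The gluing laws give
\[ \sum_i\LM(\s+iF;a)=\langle y^{\LM},af(x^{\LM})\rangle=\langle y^{\SW},zaf(x^{\SW})\rangle=\sum_i\SW(\s+iF;za). \]
If $a$ has degree $d(\s)$, only $i=0$ contributes on the left. On the right, the $i$th term involves only the component $z_i$ of $z$ of degree $2ki$. Since $z_0=1$, this is the asserted formula.

For the last assertion we may assume that $d(\s)\geq0$. The correction terms then have positive dimension, so they vanish if $X$ has simple type. In general, the adjunction inequality of Ozsv\'ath and Szab\'o \cite[Theorem 1.4]{OS} says that $\SW(\s+iF;z_ia)\neq0$ implies $2k+\deg z_i\leq2g-2$. For $i\geq 1$ this is impossible when $2k\geq g$.
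\end{proof}

\begin{proof}[Proof of Theorem A]
If $b^+$ is even, then $d(\s)$ is odd, and both invariants vanish because $b_1=0$. So let $b^+=2m+1$, and assume that $d(\s)\geq0$. Let $l$ be the largest power of 2 dividing $m$. The hypotheses give $k\geq l$. By Theorem B, it suffices to show that $\SW_X(\s')$ is even whenever $d(\s')=2r\geq2l$.

This is a case of the divisibility theorem of Bauer and Furuta \cite{BF}; compare also \cite{KNY}. Their invariant is a stable map $\mathbb{CP}^{m+r}\to S^{2m}$ which pulls back the generator to $\SW_X(\s')\,h^m$, where $h$ is the hyperplane class. This class must be killed by all Steenrod squares of positive degree. But $\mathrm{Sq}^{2l}h^m=\binom{m}{l}h^{m+l}$ is non-zero when $r\geq l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
The intersection form of $\widehat X$ is odd and indefinite, so classes of square zero span its rational homology. As $c_1(\widehat\s)$ is not torsion, there is a class $F$ with $F^2=0$ on which $c_1(\widehat\s)$ is as large as we please. It is the fibre class of a map to $S^2$.

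By \cite{Wil,BS}, this map is homotopic to a simplified wrinkled fibration, whose genus may be taken to be at least two. Replacing each cusp by a Lefschetz point \cite{Le1} gives a simplified broken fibration. Its vanishing cycles are non-separating, because each crosses a vanishing cycle of the fold once. Now apply Theorem A and the blow-up formula $\SW_{\widehat X}(\widehat\s)=\SW_X(\s)$.
\end{proof}

\end{document}
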